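\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\sE{\mathcal E}\def\sF{\mathcal F}\def\sX{\mathcal X}\def\sH{\mathcal H}
\def\bE{\mathbb E}\def\bP{\mathbb P}\def\bQ{\mathbb Q}\def\bR{\mathbb R}
\def\eps{\varepsilon}\def\ol{\overline}
\def\UHK{\mathrm{UHK}}\def\HK{\mathrm{HK}}\def\LB{\mathrm{LB}}
\def\FK{\mathrm{FK}}\def\CSA{\mathrm{CSA}}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{\bf Rigidity of heat kernel upper bounds and pointwise stability of heat kernels}
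\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gaussian and sub-Gaussian heat kernel upper bounds on a doubling metric measure space are preserved by bounded perturbations of the Dirichlet form. We prove the converse: any two diffusions which satisfy the same upper bound are bounded perturbations of each other. We then show that their heat kernels are pointwise comparable, provided that, for one of them, the near-diagonal lower bound holds for some pair among any $N+1$ points. For $N=1$ this says that, on a space which carries one diffusion with two-sided bounds, upper bounds imply lower bounds. For $N>1$ it extends Aronson's theorem to spaces where the Harnack inequality can fail, including all minimal submanifolds with Euclidean volume growth. We also prove that upper bounds alone imply a Harnack inequality in time.
\end{abstract}

\section{Introduction}

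Throughout this paper $(\sX,d)$ is a connected, unbounded metric space whose closed balls are compact, and $m$ is a Radon measure with full support. We put $V(x,r)=m(B(x,r))$, and always assume {\em volume doubling} (VD): $V(x,2r)\le C_DV(x,r)$. By a {\em diffusion} on $(\sX,d,m)$ we mean a regular, strongly local, stochastically complete Dirichlet form $(\sE,\sF)$ on $L^2(\sX,m)$; see \cite{FOT}. Its semigroup is $(P_t)$, its energy measure is $\Gamma$, and its Hunt process is $(X_t,\bP^x)$. The process and the heat kernel $p_t(x,y)$ are defined on the complement $\sX_0$ of a properly exceptional set, on which $p_t$ is symmetric and satisfies the Chapman--Kolmogorov equation. Objects belonging to a second diffusion $\sE'$ carry a prime.

Fix $\beta_L,\beta\ge2$, and let $\Psi(r)=r^{\beta_L}$ for $r\le1$ and $\Psi(r)=r^\beta$ for $r>1$. Set
$$\rho=\Psi^{-1},\qquad v(x,t)=V(x,\rho(t)),\qquad \Phi(R,t)=\sup_{s>0}\Big(\frac Rs-\frac t{\Psi(s)}\Big).$$
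The upper bound $\UHK(\Psi)$ is the estimate
$$p_t(x,y)\le \frac{C}{v(x,t)}\exp\big(-\Phi(c\,d(x,y),t)\big),\qquad t>0,\ x,y\in\sX_0,$$
and $\HK(\Psi)$ means that a lower bound of the same form holds as well. In the Gaussian case $\Psi(r)=r^2$ we write $\UHK(2)$ and $\HK(2)$. We call $\sE'$ a {\em bounded perturbation} of $\sE$ if
\be\label{e:bp}
\sF'=\sF,\qquad C^{-1}\sE(f,f)\le\sE'(f,f)\le C\sE(f,f),\quad f\in\sF,
\ee
and we call a property {\em stable} if it survives such perturbations.

Aronson \cite{Ar} proved that every bounded perturbation of Brownian motion on $\bR^n$ satisfies
\be\label{e:ar}
C_1^{-1}p_{t/C_2}(x,y)\le p'_t(x,y)\le C_1p_{C_2t}(x,y).
\ee
The corresponding statement for Green functions is due to Littman, Stampacchia and Weinberger \cite{LSW}. On other spaces \eqref{e:ar} has been reached by showing that $\HK(\Psi)$ is stable. This was done in \cite{Gr1,SC} for Gaussian bounds and in \cite{BB,BBK} for general $\Psi$; see \cite{GHL2,EB} for simpler characterizations. These results concern spaces with a Poincar\'e inequality and a parabolic Harnack inequality. Beyond that class, two-sided estimates have been obtained for particular geometries, such as connected sums \cite{GS,GI}. There are also comparison theorems for perturbations which are small at infinity \cite{An,GP}. In general \eqref{e:ar} is false, since even the Liouville property is unstable \cite{Ly}.

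Upper bounds hold much more widely than two-sided ones. Extending the Gaussian result of \cite{Gr2}, Andres and Barlow \cite[Theorem 1.12]{AB} proved that $\UHK(\Psi)$ is equivalent to the Faber--Krahn inequality $\FK(\Psi)$ together with a cutoff inequality $\CSA(\Psi)$; see also \cite{GHL2}. Combined with \cite[Theorem 1.16]{AB}, this shows that a bounded perturbation of a diffusion with $\UHK(\Psi)$ is again a diffusion with $\UHK(\Psi)$. It was shown recently that $\CSA(\Psi)$ cannot be replaced here by a capacity bound \cite{GSYZ}, and that near-diagonal lower bounds imply upper bounds \cite{GSYZ,LS}.

We ask how much of the diffusion, and of its heat kernel, is determined by the upper bound. Our first theorem is the converse of the stability theorem of \cite{AB}.

\begin{theorem}\label{T:rigid}
Let $\sE$ and $\sE'$ be diffusions on $(\sX,d,m)$ which both satisfy $\UHK(\Psi)$. Then \eqref{e:bp} holds.
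\end{theorem}

If both forms satisfy $\HK(\Psi)$ this is known, because both domains are then the same Besov space \cite{GHL1}. That argument uses the lower bound for one of the two inclusions.

To compare heat kernels we use the following weak form of the near-diagonal lower bound.

\begin{definition}
Points $x,y\in\sX_0$ are {\em $\eps$-linked} if
$$p_t(x,y)\ge\frac{\eps}{v(x,t)+v(y,t)}\quad\text{for all $t>0$ with }d(x,y)\le\eps\rho(t).$$
Condition $\LB(N)$ holds if there is $\eps>0$ such that, among any $N+1$ distinct points of $\sX_0$, some two are $\eps$-linked.
\end{definition}

Thus $\LB(1)$ is the usual near-diagonal lower bound. Our main result is as follows.

\begin{theorem}\label{T:main}
Let $\sE$ be a diffusion satisfying $\UHK(\Psi)$ and $\LB(N)$. Let $\sE'$ be any diffusion on $(\sX,d,m)$ satisfying $\UHK(\Psi)$; equivalently, let $\sE'$ be any bounded perturbation of $\sE$. Then \eqref{e:ar} holds for all $t>0$ and all $x,y$ outside a properly exceptional set. In particular $\sE'$ satisfies $\LB(N)$.
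\end{theorem}

The case $N=1$ already gives the following.

\begin{corollary}\label{C:one}
If some diffusion on $(\sX,d,m)$ satisfies $\HK(\Psi)$, then every diffusion on $(\sX,d,m)$ which satisfies $\UHK(\Psi)$ satisfies $\HK(\Psi)$.
\end{corollary}

For $N>1$ the theorem applies to spaces with no Harnack inequality and no explicit formula for the heat kernel.

\begin{corollary}\label{C:min}
Let $M$ be a connected, properly immersed minimal submanifold of $\bR^k$, of dimension $n\ge2$ and without boundary. Suppose that its volume inside $\{|x|<r\}$ is at most $\Theta r^n$ for all $r$. Let $A$ be a measurable symmetric section of $\mathrm{End}(TM)$ with $\Lambda^{-1}\le A\le\Lambda$. Then the heat kernels $p$ of $\Delta_M$ and $p'$ of $\mathrm{div}(A\nabla)$ satisfy \eqref{e:ar}, with constants depending only on $n,\Theta,\Lambda$. If $n\ge3$, the two Green functions are comparable.
\end{corollary}

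One ingredient of the proof needs no lower bound at all. Let $D$ be open. We call a bounded Borel function $u$ on $[0,T']\times\sX_0$ {\em caloric in $D$} if $u(t,x)=\bE^xu(t-\sigma,X_\sigma)$ for all $t\le T'$, $x\in D\cap\sX_0$ and stopping times $\sigma\le t\wedge\tau_D$. Here $\tau_D$ is the exit time from $D$.

\begin{theorem}\label{T:harn}
Let $\sE$ be a diffusion satisfying $\UHK(\Psi)$. Let $T=\Psi(r)$, and let $u\ge0$ be caloric in $B(x_0,r)$ on the time interval $[0,4T]$. Then
$$u(s,x)\le Cu(t,x),\qquad s\in[T,2T],\ t\in[3T,4T],\ x\in B(x_0,r/4)\cap\sX_0 .$$
Consequently there is $\gamma_0$ such that
\be\label{e:th}
p_s(x,y)\le C(t/s)^{\gamma_0}p_t(x,y),\qquad t\ge2s>0,\ x,y\in\sX_0 .
\ee
\end{theorem}

\begin{remark}
1. The hypothesis $\LB(N)$ cannot be removed from Theorem \ref{T:main}: see Example \ref{E:pump}. We do not claim that it is necessary for \eqref{e:ar}.\\
2. Given \cite{AB}, Corollary \ref{C:one} contains the stability of $\HK(\Psi)$ proved in \cite{BB,BBK}. Our proof uses no Poincar\'e inequality.\\
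3. Bombieri and Giusti \cite{BG} proved the Harnack inequality for uniformly elliptic operators on area minimizing hypersurfaces. It fails on general minimal submanifolds, for instance on higher dimensional catenoids. Corollary \ref{C:min} covers these, and all connected smooth complex affine varieties.\\
4. Regularity is essential in Theorem \ref{T:rigid}. Reflected Brownian motion in the two halves of $\bR^n$ satisfies $\UHK(2)$, but its form is not regular on $\bR^n$.
\end{remark}

The paper is organized as follows. Section 2 shows that $\UHK(\Psi)$ determines all capacities, and recovers the energy from them. Section 3 proves Theorem \ref{T:harn}. Section 4 reformulates $\LB(N)$ as the existence of a solution of the heat equation which attains the upper bound at every scale. Section 5 transfers this property from $\sE$ to $\sE'$, and Section 6 completes the proof of Theorem \ref{T:main}. Section 7 contains the examples.

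The letters $c,C$ denote positive constants whose values may vary. Unless indicated otherwise, they depend only on $\Psi$ and on the constants in VD, $\UHK(\Psi)$ and $\LB(N)$.

\section{Comparison of capacities and energies}

From now on $\sE$ and $\sE'$ are diffusions satisfying $\UHK(\Psi)$. Since $\Phi(R,t)\ge R/\rho(t)-1$,
\be\label{e:ub}
p_t(x,y)\le Cv(x,t)^{-1}e^{-c\,d(x,y)/\rho(t)} .
\ee
By VD and stochastic completeness, $\bP^x(d(x,X_t)\ge r)\le Ce^{-cr/\rho(t)}$. The strong Markov property then gives
\be\label{e:exit}
\bP^x(\tau_{B(x,r)}\le t)\le Ce^{-cr/\rho(t)},
\ee
and Cauchy--Schwarz gives $p_t(x,x)\ge c/v(x,t)$.

For a measure $\nu$ on $\sX_0$ write $P_t\nu(x)=\int p_t(x,y)\nu(dy)$ and $\langle\nu,f\rangle=\int f\,d\nu$. Note that $\langle\nu,P_t\nu\rangle=\|P_{t/2}\nu\|_2^2$ is non-increasing in $t$. Put
$$G_t=\int_0^tP_s\,ds,\qquad R_t=\int_0^\infty e^{-s/t}P_s\,ds,$$
and denote the kernels by $G_t(x,y)$ and $R_t(x,y)$. Let $\Cp_t$ be the capacity associated with $\sE(f,f)+t^{-1}\|f\|_2^2$, and let $\sigma_S$ be the entrance time of $S$.

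We use the following standard facts from \cite[Chapters 2, 4, 5]{FOT}. Functions in $\sF$ are taken quasi-continuous, and so are continuous along paths from q.e.\ starting point. A compact set $S$ carries an equilibrium measure $\nu$, which charges no polar set and satisfies
$$R_t\nu=\bE^\cdot e^{-\sigma_S/t}\ \text{ q.e.},\qquad \nu(S)=\langle\nu,R_t\nu\rangle=\Cp_t(S).$$
Integrating the first identity gives
\be\label{e:hit}
\bP^m(\sigma_S\le t)\le e\,t\Cp_t(S).
\ee
A finite measure $\nu$ on $S$ which charges no polar set is the Revuz measure of a continuous additive functional which vanishes up to time $\sigma_S$. Hence the {\em domination principle}: if $R_t\nu\le1$ q.e.\ on $S$, then $R_t\nu\le\bE^\cdot e^{-\sigma_S/t}$ q.e.

\begin{lemma}\label{L:en}
For every finite measure $\nu$ on $\sX_0\cap\sX_0'$ and $t>0$, we have $\langle\nu,P_t\nu\rangle\asymp\langle\nu,P'_t\nu\rangle$.
\end{lemma}

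\begin{proof}
Let $\{x_i\}$ be a maximal $\rho(t)$-separated set and $B_i=B(x_i,\rho(t))$. We show that $\langle\nu,P_t\nu\rangle\asymp\sum_i\nu(B_i)^2/m(B_i)$. On $B_i\times B_j$,
$$p_t\le C(m(B_i)m(B_j))^{-1/2}e^{-c\,d(x_i,x_j)/\rho(t)},$$
so the upper bound follows from Schur's test. If $L$ is a large constant then $\int_{LB_i}P_{t/2}\nu\,dm\ge\frac12\nu(B_i)$, by \eqref{e:exit}. The lower bound follows from Cauchy--Schwarz and the bounded overlap of the balls $LB_i$.
\end{proof}

\begin{lemma}\label{L:cap}
$\Cp_t(S)\asymp\Cp'_t(S)$ for all compact $S$ and $t>0$.
\end{lemma}

\begin{proof}
Let $\nu$ be the equilibrium measure of $S$ for $\sE'$, and $u_s=P'_s\nu$. Lemma \ref{L:en} gives
$$\langle u_s,R_tu_s\rangle\le C\langle u_s,R'_tu_s\rangle\le C\Cp'_t(S).$$
Let $g\in\sF\cap C_c(\sX)$ with $g\ge1$ on $S$. Since $g$ is continuous,
$$\Cp'_t(S)\le\langle\nu,g\rangle=\lim_{s\to0}\langle u_s,g\rangle\le C\big(\sE(g,g)+t^{-1}\|g\|_2^2\big)^{1/2}\Cp'_t(S)^{1/2}.$$
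By regularity the infimum of the bracket over such $g$ is $\Cp_t(S)$. Now exchange the two forms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rigid}]
Let $f\in\sF\cap C_c(\sX)$ and $t>0$. Put $r_k=2^k\rho(t)$, $T_k=\Psi(r_k)$ and $D=\diam X'[0,t]$. Let $\Omega_0=\{D\le r_0\}$, and $\Omega_k=\{r_{k-1}<D\le r_k\}$ for $k\ge1$. We claim that, for compact $S$,
\be\label{e:hk}
\bP'^m(\sigma_S\le t,\ \Omega_k)\le Ce^{-c2^k}T_k\Cp_{T_k}(S).
\ee
For $k=0$ this is \eqref{e:hit} and Lemma \ref{L:cap}. If $k\ge1$, then either the part of the path after the first visit to $S$, or the part before the last visit, has diameter at least $r_k/4$. By time reversal these two events have the same measure. The strong Markov property and \eqref{e:exit} bound the first by $Ce^{-c2^k}\bP'^m(\sigma_S\le T_k)$, and \eqref{e:hk} follows.

Fix $k$ and a ball $B$ of radius $r_k$. Choose a constant $L$ so that $\bP^y(X_{T_k}\in LB)\ge\frac12$ for $y\in4B\cap\sX_0$. Taking quantiles of $f$ on $LB$, we find a set $Y\subset\bR$ of at most $n$ points such that each component $J$ of $\bR\setminus Y$ satisfies $m(LB\cap f^{-1}(J))\le m(LB)/n$. Let $g=\mathrm{dist}(f,Y)$. If $n$ is a large constant then, by \eqref{e:ub}, $X_{T_k}$ lies in any given one of the sets $LB\cap f^{-1}(J)$ with $\bP^y$-probability at most $\frac14$. Therefore
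\be\label{e:quant}
g(y)^2\le4\,\bE^y(f(X_{T_k})-f(y))^2,\qquad y\in4B\cap\sX_0 .
\ee

By $\CSA(\Psi)$, which holds by \cite[Theorem 1.12]{AB}, there is $\varphi\in\sF$ with $0\le\varphi\le1$, $\varphi=1$ on $3B$ and $\varphi=0$ off $4B$, for which
$$\sE(g\varphi,g\varphi)\le C\int_{4B}d\Gamma(g,g)+\frac C{T_k}\int_{4B}g^2dm .$$
Let $S_j=\{g\ge2^j\}\cap\ol{2B}$, $j\in\mathbb Z$. Following Maz'ya \cite{Ma}, we test the capacity of $S_j$ with $(2^{1-j}g\varphi-1)_+\wedge1$. Since $\Gamma(g,g)\le\Gamma(f,f)$, strong locality gives
\be\label{e:maz}
\sum_j4^jT_k\Cp_{T_k}(S_j)\le CT_k\int_{4B}d\Gamma(f,f)+C\int_{4B}g^2dm .
\ee

On $\Omega_k\cap\{X'_0\in B\}$ the path stays in $2B$ up to time $t$. The set $f(X'[0,t])$ is an interval, each point of which is within $g^*=\sup_{s\le t}g(X'_s)$ of $Y$. So its length is at most $2ng^*$. By \eqref{e:hk} and \eqref{e:maz},
$$\bE'^m\big[(f(X'_t)-f(X'_0))^2;\ \Omega_k,\ X'_0\in B\big]\le Ce^{-c2^k}\Big(T_k\int_{4B}d\Gamma(f,f)+\int_{4B}g^2dm\Big).$$
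Sum this over a cover by balls $B$ for which the $4B$ have bounded overlap. By \eqref{e:quant} and the inequality $\bE^m(f(X_T)-f(X_0))^2\le2T\sE(f,f)$, the sum is at most $Ce^{-c2^k}T_k\sE(f,f)$. Summing over $k$, we obtain
$$\langle f-P'_tf,f\rangle\le Ct\,\sE(f,f).$$
Letting $t\to0$ shows that $f\in\sF'$ and $\sE'(f,f)\le C\sE(f,f)$. By regularity this extends to all $f\in\sF$. The reverse inequality follows by symmetry.
\end{proof}

The two forms therefore have the same polar sets and the same quasi-continuous functions. From now on we take $\sX_0=\sX_0'$, with complement properly exceptional for both.

\section{Mean value and Harnack inequalities}

In this section $D=B(x_0,r)$, $T=\Psi(r)$ and $V=m(D)$. Let $(P^D_t)$ be the semigroup killed on leaving $D$.

\begin{lemma}\label{L:cell}
There is a Borel partition $E_1,\dots,E_n$ of $B(x_0,r/2)\cap\sX_0$, with $n\le C$, such that for $f\ge0$
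$$P^D_tf(y)\ge\frac cV\int_{E_i}f\,dm,\qquad y\in E_i,\ t\in[T/2,4T].$$
\end{lemma}

\begin{proof}
Choose $s=\delta T\le T/4$ so that $\bP^y(\tau_D\le s)\le\frac12$ for $y\in B(x_0,r/2)\cap\sX_0$. Let $\ell_y$ be the density at time $s/2$ of the killed process started at $y$, and let $k_y=P^D_{s/2}\ell_y$. Then $\|\ell_y\|_2^2\le C/V$ and $\langle\ell_y,P^D_s\ell_y\rangle=\|k_y\|_2^2\ge1/(4V)$. Jensen's inequality for the spectral measure of $\ell_y$ gives
$$\langle k_y,P^D_uk_y\rangle\ge c_1/V,\qquad0\le u\le4T.$$

By \eqref{e:ub} the Hilbert--Schmidt norm of $P^D_{s/2}$ is at most $C$, so at most $C\eta^{-2}$ of its eigenvalues exceed $\eta$. The vectors $V^{1/2}k_y$ thus lie within $C\eta$ of a ball of radius $C$ in a subspace of dimension at most $C\eta^{-2}$. So we can partition $B(x_0,r/2)\cap\sX_0$ into at most $n(\eta)$ sets, on each of which $\|k_y-k_z\|_2\le C\eta V^{-1/2}$. For a.e.\ $z$ the density at time $t$ of the killed process started at $y$ is $\langle k_z,P^D_{t-2s}k_y\rangle$. If $y$ and $z$ belong to the same set, this is at least $(c_1-C\eta)/V$. Take $\eta$ small.
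\end{proof}

Fix $s\in[T,2T]$, and for $a\in[0,1]$ let
$$Q(a)=[s-aT/2,s]\times\big(B(x_0,(1+a)r/4)\cap\sX_0\big).$$
The next lemma is the $L^1$ mean value inequality of \cite[Section 4]{AB}. We give a short proof suited to our definition of caloric functions.

\begin{lemma}\label{L:mv}
Let $w$ be the positive part of a function which is caloric in $D$ on $[0,s]$. There is a constant $\gamma$ such that, for $0\le a<b\le1$,
$$\sup_{Q(a)}w\le\frac{C}{(b-a)^\gamma\,TV}\int_{Q(b)}w\,dm\,dt .$$
\end{lemma}

\begin{proof}
Let $r'=(b-a)r/8$ and $s_0=\delta\Psi(r')$. For $(t,x)\in Q(a)$ and $s'\in[s_0/2,s_0]$, stop the process at time $s'\wedge\tau_{B(x,r')}$. If $\delta$ is small, \eqref{e:ub} and \eqref{e:exit} give
$$w(t,x)\le\tfrac12\sup_{Q(b)}w+\frac C{v(x,s_0)}\int_{B(x,r')}w(t-s',y)\,m(dy).$$
Averaging over $s'$ gives the required bound, with an additional term $\frac12\sup_{Q(b)}w$. As this holds for all $a<b$ and $w$ is bounded, the usual iteration \cite[Lemma V.3.1]{Gi} removes that term.
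\end{proof}

With a single set $E_i$, the two lemmas would give the parabolic Harnack inequality at once; compare \cite{FS}. In general we remove the sets one at a time. Harnack type inequalities with finitely many reference points are known at the boundary of John domains \cite{AHL}.

\begin{proof}[Proof of Theorem \ref{T:harn}]
Let $H(s',y)=u(s'+t-s,y)$, and order the sets $E_i$ so that the numbers
$$a_i=\frac1{TV}\int_{s-T/2}^s\int_{E_i}u\,dm\,ds'$$
decrease. By Lemma \ref{L:cell}, $H\ge c_1a_i$ on the part of $Q(1)$ lying over $E_i$. Put $w_k=(u-kAH)_+$ and $Q_k=Q(1-k/n)$. We claim that, if $A$ is a large constant, $w_k$ vanishes on the part of $Q_k$ lying over $E_1\cup\dots\cup E_k$.

There is nothing to prove for $k=0$. If the claim holds for some $k<n$, Lemma \ref{L:mv} gives
$$\sup_{Q_{k+1}}w_k\le C\sum_{i>k}a_i\le Cna_{k+1}\le Ac_1a_{k+1}.$$
Over $E_1\cup\dots\cup E_{k+1}$ the right side is at most $AH$, so the claim holds for $k+1$. The case $k=n$ says that $u\le nAH$ on $Q(0)$, which is the first assertion.

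Applying this to $u(t,x)=p_{T+t}(x,y)$, we get $p_s\le Cp_t$ whenever $t/s\in[4/3,5/2]$. Iteration gives \eqref{e:th}.
\end{proof}

\section{Equivalent forms of the lower bound}

Given $x\in\sX$ and $\eps\in(0,1)$, write
$$B_t=\{y\in\sX_0:d(x,y)\le\eps\rho(t)\},\qquad B^-_t=\{y\in\sX_0:d(x,y)\le\tfrac12\eps\rho(t)\}.$$
We consider probability measures $\kappa$ on $\sX_0$ for which
\be\label{e:sat}
P_t\kappa\ge\eps/v(x,t)\quad\text{on }B_t .
\ee

\begin{proposition}\label{P:eq}
The following are equivalent, with quantitative control of the constants.\\
(a) $\LB(N)$ holds for some $N$.\\
(b) There are $N,\eps$ such that, for all $x\in\sX$ and $t_0>0$, the ray $[t_0,\infty)$ is a union of at most $N$ intervals $[a,a^*)$ with the following property: some $\kappa$ carried by $B(x,\rho(a))$ satisfies \eqref{e:sat} for all $t\in[a,a^*)$.\\
(c) There is $\eps$ such that, for all $x\in\sX$ and $t_0>0$, some $\kappa$ satisfies \eqref{e:sat} for all $t\ge t_0$.
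\end{proposition}

\begin{proof}
(a) $\Rightarrow$ (b). Let $\eps_0<1$ be the constant in $\LB(N)$. By the on-diagonal lower bound we may assume that every point is linked to itself. Let $t_k=2^kt_0$. Choose sets $Y_0\subset Y_1\subset\cdots$, where $Y_k$ is a maximal set of pairwise unlinked points within distance $\frac14\eps_0\rho(t_{k+1})$ of $x$. Since $1\le|Y_k|\le N$, at most $N$ different sets occur. Let $t\in[t_k,t_{k+1})$ and $d(x,y)\le\frac14\eps_0\rho(t)$. Then $y$ is linked to some $z\in Y_k$, and $d(y,z)\le\eps_0\rho(t)$, so $p_t(z,y)\ge c/v(x,t)$. On each maximal interval where $Y_k$ is constant, take $\kappa$ uniform on $Y_k$.

(b) $\Rightarrow$ (c). Average the measures.

(c) $\Rightarrow$ (a). We first note that a lower bound at one time persists. Suppose that $p_s(y,z)\ge c/v(y,s)$ and $d(y,z)\le C\rho(s)$. By \eqref{e:ub}, the function $\eta=p_{s/2}(y,\cdot)\wedge p_{s/2}(z,\cdot)$ has integral at least $c$. For $t\ge s$ the function $P_{(t-s)/2}\eta$ has the same integral, and is at most $p_{t/2}(y,\cdot)$. So half of its mass lies in $B(y,C\rho(t))$, and
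\be\label{e:pers}
p_t(y,z)\ge\|P_{(t-s)/2}\eta\|_2^2\ge c/v(y,t),\qquad t\ge s .
\ee

Let $n$ be a constant, fixed below, and let $F_1\subset\sX_0$ be a finite set, large in terms of $n$. Given $F_k$, put $r_k=\diam F_k$. By VD there is $F_{k+1}\subset F_k$ with diameter at most $r_k/8$ and $|F_{k+1}|\ge c|F_k|$. Choose $z_k\in F_k$ with $d(z_k,F_{k+1})\ge r_k/4$. Take $x\in F_n$ and $t_k=\Psi(2r_k/\eps)$, so that $z_k\in B^-_{t_k}$ for $k\le n$. Let $\kappa$ be given by (c) with $t_0=t_n$.

By \eqref{e:ub} and \eqref{e:exit}, if $\delta$ is small then the sets
$$A_k=\{y\in B_{t_k}:p_{\delta t_k}(z_k,y)\ge\tfrac14v(x,t_k)^{-1}\}$$
have measure at least $cv(x,t_k)$. Hence $\bP^\kappa(X_{t_k}\in A_k)\ge c_1$. If $n\ge2/c_1$, Cauchy--Schwarz gives $j<k$ with
$$\bP^\kappa(X_{t_k}\in A_k,\ X_{t_j}\in A_j)\ge c_1^2/2 .$$
Here $t_k\le t_j/64$. On $A_k$ we have $P_{t_k}\kappa\le C/v(x,t_k)\le Cp_{\delta t_k}(z_k,\cdot)$. So the process started at $z_k$ lies in $A_j$ at time $\delta t_k+t_j-t_k$ with probability at least $c$. Therefore $p_s(z_k,z_j)\ge c/v(x,t_j)$ for some $s\in[t_j/2,2t_j]$. Since $d(z_j,z_k)\asymp\rho(t_j)$, \eqref{e:pers} shows that $z_j$ and $z_k$ are $c$-linked.
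\end{proof}

Define
$$k_T(x,y)=\int_{\Psi(d(x,y))\wedge T}^{2T}\frac{dt}{v(x,t)} .$$
By VD, reducing the lower limit by a bounded factor changes this integral only by a bounded factor. Integrating \eqref{e:ub} gives, for either diffusion,
\be\label{e:env}
G_T(x,y)\le eR_T(x,y)\le Ck_T(x,y).
\ee
The reverse inequality may fail, but $\LB(N)$ provides a substitute.

\begin{lemma}\label{L:env}
Suppose that $\sE$ satisfies $\LB(N)$. For every finite measure $\nu$ on $\sX_0$, $x\in\sX$ and $0<T_1\le T$,
$$\int k_T(x,y)\nu(dy)\le C\nu(\sX)\int_{T_1}^{2T}\frac{dt}{v(x,t)}+C\sup_{B(x,\rho(T_1))\cap\sX_0}R_T\nu .$$
\end{lemma}

\begin{proof}
Let $\eps$ be as in Proposition \ref{P:eq}(b), and choose $L$ with $\rho(t)\le\eps\rho(Lt)$ for all $t$. In the integral defining $k_T$, the times $t\ge T_1/L$ contribute at most the first term. Fix $t_0>0$, and let $\kappa$ be the sum of those measures in (b) for which $a\le T_1$. It has mass at most $N$ and is carried by $B(x,\rho(T_1))$. Moreover
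$$\int_{t_0}^{T_1/L}\frac{\nu(\{y:d(x,y)\le\rho(t)\})}{v(x,t)}\,dt\le C\int_0^{T_1/L}\langle\nu,P_{Lt}\kappa\rangle\,dt\le C\langle\kappa,R_T\nu\rangle .$$
Let $t_0\to0$.
\end{proof}

\section{Proof of LB from upper heat kernel bounds}

\begin{proposition}\label{P:tr}
If $\sE$ satisfies $\LB(N)$, then $\sE'$ satisfies $\LB(N')$ for some $N'$.
\end{proposition}

The proof is a downward induction on the mass of the set where an excessive function is large. It is in the spirit of the lower bounds for products of balanced stochastic matrices in \cite{TN}.

Fix $x$, an interval $[a,a^*)$ and a measure $\kappa$ as in Proposition \ref{P:eq}(b) for $\sE$. No constant below depends on these choices. Write $v(t)=v(x,t)$, and let $\mu_t$ be the probability measure with density $P_t\kappa$. By \eqref{e:ub} and VD, for $u\ge a$ and $s>0$,
\be\label{e:mub}
P_s\mu_u(w)+P'_s\mu_u(w)\le Cv(u+s)^{-1}e^{-c\,d(x,w)/\rho(u+s)} .
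\ee
It follows that, for $a\le u\le t$,
\be\label{e:Rmu}
R_t\mu_u(w)+R'_t\mu_u(w)\le C\int_{(2u)\wedge t}^t\frac{1_{B^-_{u'}}(w)}{v(u')}\,du'+\frac{Ct}{v(t)} .
\ee
Indeed, let $u_1=2u\vee\Psi(2d(x,w)/\eps)$. The times $u+s\le u_1$ contribute at most $C(u_1\wedge t)/v(u_1)$. This is bounded by the first term if $2u_1\le t$, and by the second otherwise. The times in $[u_1,t]$ contribute to the first term, and later times to the second.

Let $\sH_t$ be the cone of bounded non-negative $h\in\sF$ with $e^{-s/t}P'_sh\le h$ for all $s>0$. Then $\sH_t\subset\sH_u$ for $u\le t$. If $h\in\sH_t$ then, from q.e.\ starting point, $e^{-s/t}h(X'_s)$ is a continuous supermartingale. By Theorem \ref{T:rigid}, $h(X_s)$ is continuous as well.

For $u\in[a,a^*)$, $w\in B^-_u$ and a small constant $\delta$, put
$$\psi_{w,u}=\frac{v(u)}u\int_0^\infty e^{-s/u}p'_{\delta u+s}(w,\cdot)\,ds .$$
Then $\psi_{w,u}\in\sH_u$ and $\psi_{w,u}\le C$.

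\begin{lemma}\label{L:psi}
There are $c_0,c_1\in(0,\frac12)$ such that, if $h\in\sH_u$, then
$$\mu_u(\psi_{w,u}\ge c_1,\ h<\tfrac34)\ge2c_0$$
for all $w\in B^-_u$ with $h(w)\le\frac12$, outside a polar set which depends only on $h$ and is empty if $h=0$.
\end{lemma}

\begin{proof}
Let $A=B_u\cap\{h<\frac34\}$ and $s\le2\delta u$. We have $\bP'^w(h(X'_s)\ge\frac34)\le\frac23e^{2\delta}$. So, by \eqref{e:exit}, $\bP'^w(X'_s\in A)\ge\frac15$ if $\delta$ is small. Hence $\int_A\psi_{w,u}\,dm\ge\delta v(u)/10$. As $m(A)\le v(u)$ and $\psi_{w,u}\le C$, the part of $A$ where $\psi_{w,u}\ge\delta/20$ has measure at least $cv(u)$. Now use \eqref{e:sat}.
\end{proof}

\begin{lemma}\label{L:mass}
For all $q,\gamma>0$ there is $c(q,\gamma)>0$ such that, for $a\le s\le t<a^*$ and $h\in\sH_t$,
$$\mu_t(h\ge1)\ge q\quad\Longrightarrow\quad\mu_s(h\ge c(q,\gamma))\ge q-\gamma .$$
\end{lemma}

\begin{proof}
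The statement is vacuous for $q>1$. So it is enough to prove it for $q$, assuming it for $q+c_0$ and every $\gamma$. We may take $\gamma\le c_0$. Put $\zeta=\gamma/20$. We will choose constants $K$, $J$ and $\eta$, in that order.

\smallskip\noindent{\em Step 1: choice of a level.}
Let $B^*$ be the closed ball with centre $x$ and radius $K\rho(t)$. Choose $K$ so large that, for each $u\in[a,t]$, each of $X$ and $X'$ started from $\mu_u$ stays in $B^*$ for a time $t$ with probability at least $1-\zeta$. We also require that $\bP'^w(\tau_{2B^*}\le t)\le\frac1{10}$ for $w\in B^*\cap\sX_0$.

The intervals $(J^{-2i-2},J^{-2i})$, $0\le i<J$, are disjoint. So, after multiplying $h$ by a number in $[1,J^{2J}]$, we may assume that
\be\label{e:gap}
m(2B^*\cap\{1/J<h<J\})\le C_Kv(t)/J .
\ee
Let $S$ be a compact subset of $Z=B^*\cap\{h=\frac12\}$. Let $\nu$ and $\nu'$ be its equilibrium measures for $\Cp_t$ and $\Cp'_t$. Then $R'_t\nu'\le2h$.

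Put $A=2B^*\cap\{h\le1/J\}$, and let $J$ be large. For q.e.\ $w\in S$ and all $t'\in[t/2,t]$ we have $\bP'^w(X'_{t'}\in A)\ge\frac12$, by \eqref{e:gap}, \eqref{e:ub} and the supermartingale property. Therefore
$$ct\,\nu'(S)\le\int_AR'_t\nu'\,dm\le2m(2B^*)/J .$$
With Lemma \ref{L:cap} this gives
\be\label{e:small}
\nu(S)+\nu'(S)\le C_Kv(t)/(Jt).
\ee
Apply Lemma \ref{L:env} to $\sE$ and $\nu$, with $T_1=T=t$. Since $R_t\nu\le1$, \eqref{e:env} and \eqref{e:small} show that $R'_t\nu\le C_K$ on $S\cap\sX_0$. By the domination principle,
\be\label{e:dom}
R'_t\nu+R'_t\nu'\le C_Kh\quad\text{q.e.}
\ee

\smallskip\noindent{\em Step 2: the level is rarely hit.}
Suppose, for a contradiction, that $\mu_s(h\ge\eta)<q-\gamma$. Let $\omega$ be the restriction of $\mu_s$ to $\{h<\eta\}$. Call $u\in[s,t]$ {\em good} if $\mu_u(h\ge\frac34)\ge q-\gamma$.

Let $u$ be good. For q.e.\ $w\in Z\cap B^-_u$, Lemma \ref{L:psi} gives $\mu_u(h+\psi_{w,u}\ge c_1)\ge q+c_0$. By the inductive hypothesis,
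$$\mu_s(h+\psi_{w,u}\ge c_2)\ge q+c_0/2,\qquad c_2=c_1c(q+c_0,c_0/2).$$
If $\eta\le c_2/2$, it follows that $\omega(\psi_{w,u}\ge c_2/2)\ge c_0/2$. Thus $\langle\omega,\psi_{w,u}\rangle\ge c_0c_2/4$, and so
$$\frac1{v(u)}\le\frac{C_q}u\int_{\delta u}^\infty e^{-t'/u}P'_{t'}\omega(w)\,dt' .$$

Now fix $u\in[s,t]$, and assume that every $u'\in[2u,t]$ is good. Integrate the last inequality over these $u'$, using
$$\int_0^{t\wedge(t'/\delta)}e^{-t'/u'}\frac{du'}{u'}\le\delta^{-1}e^{-t'/t}.$$
By \eqref{e:Rmu} we obtain
$$R_t\mu_u+R'_t\mu_u\le C_qR'_t\omega+Ct/v(t)\quad\text{q.e.\ on }Z .$$
We have $\bP^{\mu_u}(\sigma_S\le t)\le e\langle\nu,R_t\mu_u\rangle$, and similarly for $X'$ and $\nu'$. By \eqref{e:dom} and \eqref{e:small}, both probabilities are at most
$$C_q\langle\omega,R'_t\nu+R'_t\nu'\rangle+C_K/J\le C_qC_K\eta+C_K/J .$$
Choose $J$ large, and then $\eta\le\frac34$ small, so that this is at most $\zeta$. Taking the supremum over $S$, we find that each process, started from $\mu_u$, enters $Z$ by time $t$ with probability at most $\zeta$.

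\smallskip\noindent{\em Step 3: $u$ is good.}
The process $X$ started from $\mu_u$ has law $\mu_t$ at time $t-u$. To pass from $\{h\le\frac12\}$ to $\{h\ge1\}$ it must enter $Z$ or visit the complement of $B^*$. Hence $\mu_u(h>\frac12)\ge q-2\zeta$.

Next start $X'$ from a point where $\frac12<h<\frac34$. Then $h(X'_{t/10})<1$ with probability at least $1-\frac34e^{1/10}>\frac16$. On this event $X'$ enters $Z$, or visits the complement of $B^*$, or lies in $B^*\cap\{\frac12<h<1\}$ at time $t/10$. Under $\bP'^{\mu_u}$ each of these has probability at most $\zeta$; for the last we use \eqref{e:mub} and \eqref{e:gap}, with $J$ large. So $\mu_u(\frac12<h<\frac34)\le18\zeta$, and $u$ is good.

The assumption made on $u$ in Step 2 is empty if $u>t/2$. By induction over dyadic intervals, every $u\in[s,t]$ is good. In particular $s$ is good, which is a contradiction. The lemma follows, with $c(q,\gamma)=\eta J^{-2J}$.
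\end{proof}

\begin{proof}[Proof of Proposition \ref{P:tr}]
Let $t\in[a,a^*)$ and $w\in B^-_t$. Lemma \ref{L:psi} with $h=0$, followed by Lemma \ref{L:mass}, gives $\mu_a(\psi_{w,t}\ge c)\ge c_0$. Hence
$$\frac1t\int_0^\infty e^{-s/t}P'_{\delta t+s}\mu_a(w)\,ds\ge\frac c{v(t)} .$$
By \eqref{e:mub}, $P'_{\delta t+s}\mu_a\le C/v(t)$. So there is a constant $L$ such that $P'_{t'}\mu_a(w)\ge c/v(t)$ for some $t'\in[\delta t,Lt]$. By \eqref{e:th}, $P'_{2Lt}\mu_a(w)\ge c/v(t)$. Average the measures $\mu_a$ over the at most $N$ intervals which cover $[t_0,\infty)$. Since $t_0$ is arbitrary, $\sE'$ satisfies Proposition \ref{P:eq}(c).
\end{proof}

\section{Comparison of heat kernels}

By Proposition \ref{P:tr}, we may now assume that both diffusions satisfy $\LB(N)$, with a common $N$. Fix $r>0$ and $T=\Psi(r)$. In this section $f$ is a non-negative bounded function in $L^2$. Then $G_tf$ is a bounded quasi-continuous element of $\sF$.

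If $z,w$ are linked for $\sE$ and $d(z,w)\le4r$, integrating the lower bound gives $G_{aT}(z,w)\ge c_1k_T(z,w)$, where $a\in\mathbb N$ and $c_1$ are constants. Let
$$W(z)=\{z\}\cup\{w\in\sX_0:\ d(z,w)\le4r,\ G_{aT}(z,w)\ge c_1k_T(z,w)\}.$$
We first show that potentials of $\sE$ behave like supermartingales for $X'$, as long as $X'$ is stopped in $W(z)$.

\begin{lemma}\label{L:key}
There are constants $C_3$ and $b_0\in\mathbb N$ such that, for all $z\in\sX_0$, $n\ge1$ and stopping times $\sigma$,
$$\bE'^z\big[e^{-\sigma/T}G_{nT}f(X'_\sigma);\ X'_\sigma\in W(z)\big]\le C_3G_{(n+b_0)T}f(z).$$
\end{lemma}

\begin{proof}
The event $X'_\sigma=z$ contributes at most $G_{nT}f(z)$. Define
$$\nu(A)=\bE'^z[e^{-\sigma/T};\ X'_\sigma\in A\cap W(z)\setminus\{z\}].$$
As $X'$ has a transition density, it avoids polar sets at positive times. So $\nu$ charges no polar set. The strong Markov property gives $R'_T\nu\le R'_T(z,\cdot)$ a.e., and therefore on $\sX_0$, since both sides are excessive.

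Let $w\in W(z)\setminus\{z\}$. Apply Lemma \ref{L:env} to $\sE'$ at the point $w$, with $T_1=\Psi(d(z,w)/4)$. On $B(w,\rho(T_1))$ we have $R'_T(z,\cdot)\le Ck_T(z,w)$. Hence
\be\label{e:supp}
G_T\nu(w)\le C\int k_T(w,y)\nu(dy)\le Ck_T(z,w)\le CG_{aT}(z,w).
\ee
Let $S\subset W(z)\setminus\{z\}$ be compact, and let $(A_s)$ be the additive functional of $X$ with Revuz measure $1_S\nu$. For a.e.\ $y$, by \eqref{e:supp},
\begin{align*}
G_T(1_S\nu)(y)=\bE^yA_T&\le\bE^y[G_T\nu(X_{\sigma_S});\ \sigma_S\le T]\\
&\le C\,\bE^y[G_{aT}(z,X_{\sigma_S});\ \sigma_S\le T]\le CG_{(a+2)T}(z,y).
\end{align*}
For the last step, apply the strong Markov property to $\int_0^{(a+1)T}p_\eta(z,X_s)\,ds$ and let $\eta\to0$. Taking the supremum over $S$ gives $G_T\nu\le CG_{(a+2)T}(z,\cdot)$ a.e. Finally,
$$\langle\nu,G_{nT}f\rangle=\sum_{i=0}^{n-1}\langle G_T\nu,P_{iT}f\rangle\le C(a+2)G_{(n+a+1)T}f(z).\qedhere$$
\end{proof}

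Next we remove the restriction on $X'_\sigma$. If this were impossible, a suitably conditioned path would contain $N+1$ pairwise unlinked points.

\begin{proposition}\label{P:stop}
Let $b=Nb_0$. Let $B$ be a ball of radius $2r$, and $F$ a closed set containing $\sX\setminus B$. For $n\ge1$ and q.e.\ $x\in B$,
$$\bE'^x[e^{-\sigma_F/T}G_{nT}f(X'_{\sigma_F})]\le CG_{(n+b)T}f(x).$$
\end{proposition}

\begin{proof}
Let $U(x)$ be the left side, $g_k=G_{(n+kb_0)T}f$, and $L=1+C_3(N+1)^2$. The function $U$ is quasi-continuous by \cite[Theorem 4.3.1]{FOT}, and $U=g_0$ on $F$. Take a starting point $x\in B$ from which $U$ and all the $g_k$ are continuous along paths. Suppose that $U(x)>L^Ng_N(x)$.

Let $\sigma_k$ be the entrance time of $\{U\le L^kg_k\}$. Then $0<\sigma_N\le\dots\le\sigma_0\le\sigma_F$. By continuity, the point $z_k=X'_{\sigma_k}$ satisfies $U(z_k)=L^kg_k(z_k)$. Let $\bQ$ be the probability measure with density $e^{-\sigma_F/T}g_0(X'_{\sigma_F})/U(x)$ with respect to $\bP'^x$. On events determined by time $\sigma_k$, its density is $e^{-\sigma_k/T}U(z_k)/U(x)$.

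For $k<j$, the strong Markov property at $\sigma_j$ and Lemma \ref{L:key} give
\begin{align*}
\bQ(z_k\in W(z_j))&=\frac{L^k}{U(x)}\bE'^x[e^{-\sigma_k/T}g_k(z_k);\ z_k\in W(z_j)]\\
&\le\frac{C_3L^k}{U(x)}\bE'^x[e^{-\sigma_j/T}g_j(z_j)]=C_3L^{k-j}\le C_3/L .
\end{align*}
So with positive probability none of these events occurs. The points $z_0,\dots,z_N$ of $\ol B\cap\sX_0$ are then distinct and pairwise unlinked for $\sE$. This contradicts $\LB(N)$.
\end{proof}

\begin{lemma}\label{L:occ}
Let $B$ be a ball of radius $2r$, and let $R^B$ be the operator $R'_T$ for $X'$ killed on leaving $B$. Then $R^Bf\le CG_{(1+b)T}f$ q.e.
\end{lemma}

\begin{proof}
Both sides are quasi-continuous, so it is enough to prove this a.e. Suppose that $R^Bf>MG_{(1+b)T}f$ on a compact set $S\subset B$ of positive measure. Let $\nu$ be the balayage of $f\,dm$ onto $S$:
$$\nu(A)=\int_Bf(x)\,\bE'^x[e^{-\sigma_S/T};\ X'_{\sigma_S}\in A,\ \sigma_S<\tau_B]\,m(dx).$$
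Then $\nu$ charges no polar set, and $R^B\nu=R^Bf$ q.e.\ on $S$. Hence
$$I:=\langle\nu,R^Bf\rangle=\langle\nu,R^B\nu\rangle\in(0,\infty).$$
Apply Proposition \ref{P:stop} with $F=S\cup(\sX\setminus B)$, $n=1$ and an arbitrary test function. By symmetry, $G_T\nu\le CG_{(1+b)T}f$ a.e. Applying $P_\eta$ and letting $\eta\to0$, we see that this holds on $\sX_0$. By Lemma \ref{L:en} and the monotonicity of $\langle\nu,P_s\nu\rangle$,
$$I\le\langle\nu,R'_T\nu\rangle\le C\langle\nu,G_T\nu\rangle\le C\langle\nu,G_{(1+b)T}f\rangle\le CI/M .$$
Thus $M\le C$.
\end{proof}

We now chain these local estimates. The scale at which this is done has to depend on the path.

\begin{proposition}\label{P:G}
There is a constant $A$ such that $G'_tf\le CG_{At}f$ q.e., for all $t>0$.
\end{proposition}

\begin{proof}
Fix a maximal $r$-separated set. To each $z$ assign, measurably, a point of this set at distance less than $r$, and let $B(z)$ be the ball of radius $2r$ about that point. Let $\tau_0=0$, and let $\tau_{n+1}$ be the first exit time from $B(X'_{\tau_n})$ after $\tau_n$.

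Let $g\ge0$ be bounded, and $U(s,y)=\bE'^y[g(X'_{\tau_{B(z)}});\ \tau_{B(z)}\le s]$ for $s\in\bR$. For $\delta\in(0,1)$ the function $U(s-T,y)-U(s-T-\delta T,y)$ is non-negative and caloric in $B(z,r)$. Apply Theorem \ref{T:harn} with earlier time $(1+\delta)T$, and average over the later time in $[3T,4T]$. This gives $U(\delta T,z)\le C\delta\,U(3T,z)$. So, for $K\ge1$,
$$\bE'^z[e^{-K\tau_1/T}g(X'_{\tau_1})]\le(C\delta+e^{-(K-1)\delta})\,\bE'^z[e^{-\tau_1/T}g(X'_{\tau_1})].$$
Take $\delta$ small and then $K$ large. By Proposition \ref{P:stop} we obtain, for q.e.\ $z$,
$$\bE'^ze^{-K\tau_1/T}\le e^{-1},\qquad\bE'^z[e^{-K\tau_1/T}G_{nT}f(X'_{\tau_1})]\le e^{-1}G_{(n+b)T}f(z).$$
We iterate these bounds, and use Lemma \ref{L:occ} for the last step. For q.e.\ $z$ and all $n\ge0$,
\begin{align}
\bP'^z(\tau_n\le t)&\le e^{Kt/T-n},\label{e:it1}\\
\bE'^z\int_{\tau_n\wedge t}^{\tau_{n+1}\wedge t}f(X'_s)\,ds&\le Ce^{Kt/T-n}G_{(n+1)(b+1)T}f(z).\label{e:it2}
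\end{align}

Use this construction at the scales $r_j=5^{-j}\rho(t)$, $j\ge0$, with $T_j=\Psi(r_j)$. Let $n_j(s)$ be the number of steps of scale $r_j$ completed by time $s$. A step of scale $r_{j-1}$ has displacement at least $5r_j$, while a step of scale $r_j$ has diameter at most $4r_j$. Hence $n_j(s)\ge n_{j-1}(s)$.

Let $M=2K\,5^{\beta_L\vee\beta}$. For $s\le t$ let $j(s)$ be the least $j$ with $n_j(s)\le Mt/T_j$; it is a.s.\ finite by \eqref{e:it1}. If $j=j(s)\ge1$, then $n_j(s)>Mt/T_{j-1}\ge2Kt/T_j$. Split $\int_0^tf(X'_s)\,ds$ according to the values of $j=j(s)$ and $n=n_j(s)$. In every case $(n+1)T_j\le(M+1)t$. So, with $A=(M+1)(b+1)$, \eqref{e:it2} gives
$$G'_tf(z)\le C\Big(e^K+\sum_{j\ge1}e^{-Kt/T_j}\Big)G_{At}f(z)\le CG_{At}f(z).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Fix an integer $k>\gamma_0\vee3$. By Proposition \ref{P:G}, $(G'_t)^kf\le C(G_{At})^kf$. We have $(G_t)^k=\int P_s\,\chi(s)\,ds$, where $\chi$ is the $k$-fold convolution of $1_{[0,t]}$. This function is supported in $[0,kt]$, is at most $s^{k-1}$, and is at least $ct^{k-1}$ on $[2t,3t]$. Using \eqref{e:th} for both diffusions we get, for a.e.\ $(x,y)$,
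$$t^kp'_t(x,y)\le C\int_0^{kAt}s^{k-1}p_s(x,y)\,ds\le Ct^kp_{2kAt}(x,y).$$
Exchanging the two diffusions, and using \eqref{e:th} to match the constants, proves \eqref{e:ar} a.e.

It remains to remove the null set. Let $\{f_i\}$ be dense in $L^2$. After enlarging the exceptional set, the functions $P_qf_i$ and $P'_qf_i$, with $q>0$ rational, are continuous along the paths of $X'$ from every point of $\sX_0$. By \eqref{e:ub}, each $p_t(\cdot,y)$ and $p'_t(\cdot,y)$ is a limit of such functions, uniformly on balls, and so has the same property. For a.e.\ $y$ and each $s>0$, \eqref{e:ar} holds a.s.\ at $(X'_s,y)$. Letting $s\to0$ gives it at $(x,y)$ for every $x\in\sX_0$. Now repeat the argument in the second variable.

Finally, by \eqref{e:ar}, points which are $\eps$-linked for $\sE$ are $c$-linked for $\sE'$. So $\sE'$ satisfies $\LB(N)$ with the original $N$.
\end{proof}

\section{Minimal submanifolds and other examples}

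Here $\Psi(r)=r^2$. In each example $\CSA(2)$ holds with Lipschitz cutoff functions. By \cite{AB}, stochastic completeness and $\UHK(2)$ then follow from VD and $\FK(2)$. The latter is the bound $\lambda_1(D)\ge cr^{-2}(V(x,r)/m(D))^\alpha$, with some $\alpha>0$, for the first Dirichlet eigenvalue of open sets $D\subset B(x,r)$.

\begin{proof}[Proof of Corollary \ref{C:min}]
Give $M$ its intrinsic metric. The monotonicity formula gives $V(x,r)\le\Theta r^n$. The Michael--Simon inequality \cite{MS} gives $V(x,r)\ge cr^n$ and $\lambda_1(D)\ge c\,m(D)^{-2/n}$. So VD and $\UHK(2)$ hold, and it is enough to verify Proposition \ref{P:eq}(c).

Fix $x\in M$, and let $w_t(y)=t^{-n/2}\exp(-|y-x|^2/4t)$, where $|\cdot|$ is the norm of $\bR^k$. As in \cite{CLY}, minimality gives
$$\Delta_Mw_t=\Big(-\frac n{2t}+\frac{|(y-x)^\top|^2}{4t^2}\Big)w_t\le\partial_tw_t ,$$
where $\top$ denotes the tangential part. Hence $w_t\ge P_{t-a}w_a$ for $t\ge a$. The function $\theta(t)=\int_Mw_t\,dm$ is therefore non-decreasing, and
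$$\|w_t-P_{t-a}w_a\|_1=\theta(t)-\theta(a).$$
By the monotonicity formula $\theta\le C\Theta$, and $\theta$ is continuous. So we can divide $[t_0,\infty)$ into at most $C/\delta$ intervals $[a,a^*)$, on each of which $\theta$ increases by at most $\delta$. For $s\in[a,a^*)$ put $t=(s+a)/2$. On $B(x,\sqrt s)$,
$$P_sw_a=P_tP_{t-a}w_a\ge P_tw_t-C\delta t^{-n/2}\ge(c-C\delta)t^{-n/2},$$
by \eqref{e:ub} and \eqref{e:exit}. Take $\delta$ small, and let $\kappa$ be the normalized sum of the measures $w_a\,dm$. Theorem \ref{T:main} now gives \eqref{e:ar}, which holds everywhere since both kernels are continuous. Integrating over $t$ compares the Green functions.
\end{proof}

\begin{example}
Let $S\subset\bR^n$ be any non-empty closed set. Let $\sX$ consist of two copies of $\bR^n$ glued along $S$, with the path metric and the sum of the two Lebesgue measures. Let $\sE$ be the sum of the two Dirichlet integrals, on pairs $f_1,f_2\in H^1(\bR^n)$ with $f_1-f_2\in H^1_0(\bR^n\setminus S)$. Then $V(x,r)\asymp r^n$, and $\FK(2)$ follows from the Euclidean inequality on each copy.

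Let $q_t$ be the Gaussian kernel, and $q^S_t$ the kernel killed on $S$. Splitting functions into even and odd parts shows that $p_t=\frac12(q_t+q^S_t)$ within a copy, and $p_t=\frac12(q_t-q^S_t)$ between the copies. Two of any three points lie in the same copy, so $\LB(2)$ holds. By Theorem \ref{T:main}, these formulas describe, in the sense of \eqref{e:ar}, the heat kernel of every uniformly elliptic symmetric divergence form operator on $\sX$. The constants do not depend on $S$.
\end{example}

\begin{example}\label{E:pump}
We show that VD and $\UHK(2)$ do not imply \eqref{e:ar}. Let $r_k=10^{k^2}$. Take two copies $\ell_0,\ell_1$ of $[1,\infty)$, joined at their endpoint $o$. For each $k\ge1$ add a copy $e_k$ of $[r_k,r_{k+1}]$, running from the point $x_k=r_k$ of $\ell_0$ to the point $y_k=r_{k+1}$ of $\ell_1$. Give this metric graph the measure $r^2dr$, where $r$ is the coordinate. For $a=1,2$, let $\sE^{(a)}$ be the form $\int(f')^2r^2dr$, with the contribution of the edges $e_k$ multiplied by $a$.

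The map $r$ is $1$-Lipschitz and at most three-to-one, and from every point there is a ray along which $r$ increases at unit speed. So $V(x,s)\asymp s(r(x)+s)^2$, and VD holds. Given a Lipschitz $f$ with compact support, let $F(r)$ be the maximum of $|f|$ on the fibre over $r$. Then $F$ is a Lipschitz function on $([1,\infty),r^2dr)$. Its energy and the measure of $\{F\ne0\}$ are at most those for $f$, while $\|f\|_2^2\le3\|F\|_2^2$. Hence $\FK(2)$ passes from the weighted half line to the graph, and both forms satisfy $\UHK(2)$.

Let $g$ be the Green function of $\sE^{(a)}$ with pole $o$. By $\UHK(2)$, $g\le C/r$. Put $u_k=r_kg(x_k)$ and $\eps_k=r_k/r_{k+1}=10^{-2k-1}$. The segment $[r_k,r_{k+1}]$ has conductance $c_k=r_k/(1-\eps_k)$. For $k\ge2$, Kirchhoff's law at $x_k$ reads
$$(c_{k-1}+(1+a)c_k)\,g(x_k)=c_{k-1}g(x_{k-1})+c_kg(x_{k+1})+ac_kg(y_k).$$
The last two terms lie in $[0,C\eps_k]$. Therefore
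$$(1+a)u_k=(1+O(\eps_{k-1}))u_{k-1}+\delta_k,\qquad0\le\delta_k\le C\eps_k .$$
Since $g>0$ and $\sum3^k\eps_k<\infty$, we get $u_k\asymp(1+a)^{-k}$. The ratio of the two Green functions at $(o,x_k)$ is thus of order $(3/2)^k$, and \eqref{e:ar} fails.
\end{example}

\end{document}
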